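\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}

\def\cc{{\circ\circ}}
\def\Gal{{\rm Gal}}
\def\perf{{\rm perf}}
\def\bfA{{\bf A}}
\def\bfF{{\bf F}}
\def\bfZ{{\bf Z}}
\def\calE{{\mathcal E}}
\def\ga{{\mathfrak a}}
\def\gm{{\mathfrak m}}
\def\gn{{\mathfrak n}}
\def\gp{{\mathfrak p}}
\def\gq{{\mathfrak q}}
\def\Om{\Omega}
\def\ve{\varepsilon}

\newtheorem{theor}{Theorem}[subsection]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{quest}[theor]{Question}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}
\newtheorem{exam}[theor]{Example}

\begin{document}

\title{Definable sets in perfect henselian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Van den Dries showed in 1989 that henselian fields of characteristic zero are algebraically bounded, so that their definable sets have a good dimension theory. This fails for imperfect fields, and Junker and Koenigsmann asked what happens for the perfect hull of $\bfF_p((t))$. We prove that in every perfect henselian field of characteristic $p$, every definable set is a finite union of open subsets of Zariski closed sets. No assumption is made on the defect, the value group or the residue field. It follows that a henselian field is very slim if and only if it is perfect.
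\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
This paper describes the topology of the sets definable in a perfect henselian field $K$ of characteristic $p$. We allow arbitrary formulas and arbitrary parameters. In the simplest case, our theorem says that a definable subset of $K$ has finite boundary, and that the boundary points are algebraic over the field generated by the parameters.

Statements of this kind are the basis of dimension theory for definable sets, and there are two standard names for them. A field is {\em very slim} \cite{JK} if model-theoretic and field-theoretic algebraic closure agree in all its elementary extensions. It is {\em algebraically bounded} \cite{vdD} if for every formula $\varphi(x,y)$, with $y$ a single variable, there are finitely many polynomials $P_i(x,y)$ such that each finite set of the form $\varphi(b,K)$ lies in the zero set of some non-zero $P_i(b,y)$. Very slim fields are algebraically bounded, and algebraically bounded fields are perfect, see \cite[\S2]{JY}.

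For valued fields these properties are usually deduced from an elimination of quantifiers. In characteristic $p$, finite extensions with defect obstruct the usual elimination arguments. We take a different route and construct many elementary maps directly, using Galois actions on discs over valuation rings of arbitrary height.

\subsection{Known results on definable sets}
Throughout the paper, a {\em henselian field} is a field with a non-trivial henselian valuation. Earlier results restrict either the field or the formulas.

(i) {\it Characteristic zero.} Henselian fields of characteristic zero are algebraically bounded by van den Dries \cite{vdD} and very slim by Junker and Koenigsmann \cite[\S5]{JK}. Walsberg and Ye \cite{WY} showed that they are {\em \'ez}, that is, they are large and their definable sets are finite unions of \'etale open subsets of Zariski closed sets.

(ii) {\it Special fields of characteristic $p$.} Algebraically maximal Kaplansky fields admit a relative elimination of quantifiers \cite{Kuh1} and can be treated like fields of characteristic zero. Model complete large fields are very slim \cite{JK}. Outside the henselian setting, Chatzidakis and Hrushovski \cite{CH} proved that perfect PAC fields are algebraically bounded.

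(iii) {\it Existential formulas.} A perfect large field has no existentially definable infinite proper subfield, by Fehm \cite{Feh}. Its existentially definable sets have the shape described in (i), by \cite[Corollary A]{WY}. This shape is not preserved by complements in general, so the result does not extend formally to other formulas.

(iv) {\it Formulas without parameters.} Anscombe \cite{Ans} studied the subsets of $F((t))$ and of its perfect hull that are definable over $F$. She proved that $\bfF_p((t))^\perf$ has no infinite proper subfield definable without parameters, and left the case with parameters open.

(v) {\it Ax--Kochen--Ershov principles.} These are known for tame fields \cite{Kuh3} and for various classes of deeply ramified fields \cite{JaK}, \cite{JS}, \cite{JKV}. They compare whole models rather than types over arbitrary subfields, and \cite{JS} notes that a relative elimination of quantifiers is lacking even for tame fields. The model theory of general perfect henselian fields is the subject of Open Problem 7 in \cite{Kuh5}.

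\subsection{The main result}
\begin{quest}[{\cite[Question 10]{JK}}]\label{question}
Is $\bfF_p((t))^\perf$ very slim?
\end{quest}

We answer this affirmatively, for all perfect henselian fields and in a rich language. For elements of a valued field write $a\sim b$ if $a=b$ or $|a-b|<|a|$. An {\em RV-expansion} of a valued field $K$ is an expansion of the ring $K$ by the valuation ring and by any further relations $P\subseteq K^n$ that are invariant under $\sim$ in each coordinate. Thus we allow arbitrary structure on the residue field and the value group, as well as an angular component map.

From now on, $K$ is a perfect henselian field of characteristic $p>0$, and definability refers to a fixed RV-expansion of $K$. An {\em $F$-variety} is a reduced locally closed subscheme of some $\bfA^n_F$. Sets of $K$-points carry the valuation topology.

\begin{theor}\label{mainth}
Let $F\subseteq K$ be a subfield, $V$ an $F$-variety and $X\subseteq V(K)$ an $F$-definable set. Then there is a dense open $F$-subvariety $U\subseteq V$ such that $X\cap U(K)$ is open and closed in $U(K)$. Consequently, $V$ is a finite disjoint union of irreducible $F$-varieties $V_i$ such that each $X\cap V_i(K)$ is open and closed in $V_i(K)$.
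\end{theor}

\begin{cor}\label{maincor}
(i) An element of $K$ is model-theoretically algebraic over a subfield $F$ if and only if it is algebraic over $F$ in the sense of field theory.

(ii) For every formula $\varphi(x,y)$ without parameters, with $y$ a single variable, there are polynomials $P_1,\dots,P_m\in\bfF_p[x,y]$, depending only on $\varphi$ and $p$, with the following property. For every $K$ and every tuple $b$ from $K$, the boundary of $\varphi(b,K)$ lies in the zero set of some non-zero $P_i(b,y)$.

(iii) Every infinite definable subset of $K$ has non-empty interior. In particular, $K$ has no infinite proper definable subfield.
\end{cor}

Together with the known results in characteristic zero, this gives a complete answer for henselian fields.

\begin{cor}\label{slimcor}
For a henselian field of any characteristic, viewed in the language of rings, the following properties are equivalent: being perfect, very slim, algebraically bounded, or \'ez.
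\end{cor}

\begin{rem}
(i) By Corollary \ref{maincor}(iii), none of the sets $\bfF_p((t))$, $\bfF_p[t]$, $\bfF_p(t)^\perf$ and $t^\bfZ$ is definable in $\bfF_p((t))^\perf$, even with parameters.

(ii) By Corollary \ref{maincor}(ii), $K$ eliminates the quantifier $\exists^\infty$ and the dimension theory of \cite{vdD} applies to it. We will also see that definable functions are generically continuous (Corollary \ref{funcor}).

(iii) We make no claim about decidability, or about imperfect fields such as $\bfF_p((t))$ beyond the fact that they are not very slim.
\end{rem}

\subsection{A stronger form of the main result}\label{strongsec}
Let $\Om$ be an algebraic closure of $K$ with the unique extension of the valuation, and set $G=\Gal(\Om/K)$.

\begin{defin}
A {\em perturbation} is a field embedding $\sigma\colon C\to\Om$ such that $C$ is a $G$-stable algebraically closed subfield of $\Om$, $\sigma$ commutes with $G$, and $\sigma(c)\sim c$ for all $c\in C$.
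\end{defin}

Since $K=\Om^G$, a perturbation maps $C\cap K$ onto $\sigma(C)\cap K$. Its inverse is again a perturbation.

\begin{theor}\label{elemth}
For every perturbation $\sigma\colon C\to\Om$, the restriction of $\sigma$ to $C\cap K$ is a partial elementary map from $K$ to $K$.
\end{theor}

Perturbations also keep track of finite extensions of $K$. This yields a uniform version of Krasner's lemma whose statement involves no logic, see Theorem \ref{krasth}.

\subsection{Overview}
A small displacement of a generic point of a variety extends to a perturbation, so Theorem \ref{mainth} follows from Theorem \ref{elemth}. The latter is proved by a back-and-forth argument in which one transcendental element is adjoined at a time. The essential step is therefore to extend a perturbation from $C$ to the function field of a curve over $C$. If we ignore the Galois action, the extensions that we need are parameterized by an open disc. The group $G$ acts on this disc, and we have to find a fixed point.

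In \S\ref{discsec} we prove a fixed point theorem for such actions. When the height is larger than one, fixed points need not exist (Example \ref{badexam}). We show that they do exist if, for each prime ideal $\gp$, the wild inertia group at $\gp$ acts trivially modulo $\gp$. In \S\ref{curvesec} we construct the disc and verify this condition. The results stated above are deduced in \S\ref{defsec}.

The only deep result that we quote is the uniformization of one-dimensional valued fields, due to Temkin \cite{Tem1} and Kuhlmann \cite{Kuh2}, \cite{Kuh4}. Several of our techniques have precedents. Over a perfect complete field of height one, a Galois-stable open disc in the affine line has a rational point. This goes back to Ax \cite{Ax} and is developed in \cite[\S3.1]{Tem2}, where it is used to treat one curve at a time over a perfect ground field. Our averaging argument is a variant of the trace estimates for deeply ramified fields, see \cite[\S6.6]{GR}. Tame forms of open discs were studied by Ducros \cite{Duc}. Finally, back-and-forth systems of Galois-equivariant embeddings are standard in the theory of PAC fields, see \cite{JKi} and \cite{CH}.

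\section{Galois actions on discs}\label{discsec}

\subsection{Valued fields}\label{valsec}
Valuations are written multiplicatively and may have any height. For a valued field $F$ we denote the valuation ring, its maximal ideal and the residue field by $F^\circ$, $F^\cc$ and $\widetilde F$. A subfield $F\subseteq\Om$ carries the induced valuation, and $F^h$ and $F^a$ denote its henselization and its algebraic closure inside $\Om$. The group $G$ acts on $\Om$ by isometries, and all its orbits are finite.

Let $L/K$ be a Galois extension, possibly infinite, and let $\gp\subset L^\circ$ be a prime ideal. The {\em inertia group} $I_\gp$ consists of the $g\in\Gal(L/K)$ such that $ga-a\in\gp$ for all $a\in L^\circ$. The {\em wild inertia group} $P_\gp$ consists of the $g$ such that $ga/a\in 1+\gp$ for all $a\in L^\times$. These are the inertia and ramification groups of the coarsening $L^\circ_\gp$. We will use the following classical facts, see \cite[\S\S5.2--5.3]{EP}. Both groups are normal in $\Gal(L/K)$, $P_\gp$ is a pro-$p$-group, and $I_\gp/P_\gp$ is abelian of order prime to $p$. Restriction to a Galois subextension $L'$ maps $P_\gp$ onto $P_{\gp\cap L'}$.

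\subsection{Nash functions}
Let $B$ be a henselian valuation ring with maximal ideal $\gm$. We write $B[T]^h$ for the henselization of $B[T]$ at the ideal $(\gm,T)$ and call its elements {\em Nash functions}. This ring is a normal domain and a filtered colimit of \'etale $B[T]$-algebras, so the derivation $f\mapsto f'$ extends to it. For a prime $\gp\subset B$ we have $B[T]^h/\gp B[T]^h=(B/\gp)[T]^h$.

Suppose that $D$ is a henselian local ring, $\beta\colon B\to D$ is a local homomorphism and $t$ lies in the maximal ideal of $D$. Then $\beta$ extends uniquely to a local homomorphism $B[T]^h\to D$ with $T\mapsto t$. We denote it by $f\mapsto f^\beta(t)$ and omit $\beta$ when it is an inclusion. In this way Nash functions can be evaluated on $\gm$, composed, and conjugated by automorphisms of $B$. Since $B[T]^h/(T^2)=B[T]/(T^2)$, for each $t\in\gm$ we have
\begin{equation}\label{taylor}
f(t+T)\in f(t)+f'(t)T+T^2B[T]^h.
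\end{equation}
In particular, $|f(s)-f(t)|\le|s-t|$ for $s,t\in\gm$. The next two lemmas are standard, and we include their proofs because the height is arbitrary.

\begin{lem}\label{newton}
If $f\in B[T]^h$ satisfies $|f(0)|<|f'(0)|^2$, then $f$ has exactly one zero $t\in B$ with $|t|<|f'(0)|$.
\end{lem}
\begin{proof}
Set $b=f'(0)$. By (\ref{taylor}) we have $f(bT)=b^2h$ with $h\equiv T$ modulo $(\gm,T^2)$, and we must show that $h$ has exactly one zero in $\gm$. The function $h$ comes from an \'etale neighborhood $Z$ of the point $(\gm,T)$ of $\bfA^1_B$, and the elements of $\gm$ correspond to the $B$-points of $Z$ through the marked point. The subscheme $h=0$ is \'etale over $B$ at that point. Since $B$ is henselian, it has exactly one $B$-point through it.
\end{proof}

\begin{lem}\label{content}
If $f\in B[T]^h$ divides a non-zero element of $B$, then $f$ is the product of an element of $B$ and a unit.
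\end{lem}
\begin{proof}
Set $A=B[T]^h$ and $S=B[T]\setminus\gm[T]$. Then $W_0=S^{-1}B[T]$ is the ring of the Gauss valuation, and $W=S^{-1}A$ is a filtered colimit of \'etale $W_0$-algebras. Any prime of $W$ lies over $\gp W_0$ for some prime $\gp\subset B$. It equals $\gp W$, because $\gp W$ is prime and the fibers of $W$ over $W_0$ are zero-dimensional. Hence $W$ is local with maximal ideal $\gm W$. It is therefore a valuation ring with the same value group as $B$, see \cite[Tag 0ASJ]{St}.

For $\beta\in B$ the elements of $S$ are non-zero-divisors on $B[T]/(\beta)$, and hence on $A/(\beta)$ by flatness. Thus $\beta W\cap A=\beta A$. Suppose now that $fh=b$ with $0\ne b\in B$. By the above, $f=\beta f_0$ and $h=\gamma h_0$ with $\beta,\gamma\in B$ and $f_0,h_0\in A\cap W^\times$. Then $|\beta\gamma|=|b|$, so $f_0h_0\in B^\times$.
\end{proof}

\subsection{A fixed point theorem}

\begin{theor}\label{fixth}
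Let $L/K$ be a finite Galois extension with group $\Gamma$. Suppose that $(g,t)\mapsto g*t$ is an action of $\Gamma$ on the set $L^\cc$ such that

(a) for each $g\in\Gamma$ there is $\phi_g\in L^\circ[T]^h$ with $g*t=\phi_g(gt)$ for all $t$;

(b) for each prime $\gp\subset L^\circ$ and each $g\in P_\gp$ we have $g*t\equiv t$ modulo $\gp$ for all $t$.

Then the action has a fixed point.
\end{theor}
\begin{proof}
By (a) we have $|g*s-g*t|\le|s-t|$, so the action descends to $L^\cc/\gq$ for every prime $\gq$.

Step 1. {\it Reduction to two consecutive primes.} For $g\in\Gamma$ let $J_g\subseteq L^\circ$ be the ideal generated by the elements $ga-a$ with $a\in L^\circ$. Since $L$ is perfect and $(ga-a)^{1/p}=g(a^{1/p})-a^{1/p}$, this ideal is closed under $p$-th roots. So it is either prime or equal to $L^\circ$. Let
$$L^\cc=\gp_0\supsetneq\gp_1\supsetneq\dots\supsetneq\gp_r=0$$
be the list consisting of $L^\cc$ and of the proper ideals among the $J_g$, including $J_1=0$. Every point is fixed modulo $\gp_0$. It suffices to show that if there is a fixed point $t_0$ modulo $\gp=\gp_i$, then there is one modulo $\gq=\gp_{i+1}$. The translated action $s\mapsto g*(t_0+s)-t_0$ also satisfies (a) and (b), so we may assume that $t_0=0$.

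From now on we work in the perfect henselian valuation ring $B=L^\circ/\gq$, with maximal ideal $\gm$. The group $I=I_\gq$ acts trivially on $B$. Thus $g*t=\phi_g(t)$ for $g\in I$ and $t\in\gm$. By (b), this action of $I$ on $\gm$ factors through the abelian group $I/P_\gq$, whose order $m$ is prime to $p$.

Step 2. {\it The case when some $g\in I$ acts non-trivially on $\gm$.} Suppose that $\phi_g'(0)\equiv1$ modulo $\gm$. Then the sum of iterates $u=\sum_{j=0}^{m-1}\phi_g^{\circ j}$ satisfies $u'(0)\equiv m$ modulo $\gm$. Applying Lemma \ref{newton} to the functions $u-u(t)$, we see that $u$ is injective on $\gm$. But $u(g*t)=u(t)$ for all $t$, so $g$ acts trivially, a contradiction.

Hence $\phi_g'(0)-1$ is a unit, and Lemma \ref{newton} applied to $\phi_g-T$ shows that $g$ has exactly one fixed point in $\gm$. Since $I$ acts through an abelian group, this point is fixed by $I$, and it is the only fixed point of $I$. Since $I$ is normal, it is fixed by $\Gamma$.

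Step 3. {\it The case when $I$ acts trivially on $\gm$.} Now $\Delta=\Gamma/I$ acts on $B$ by automorphisms and on $\gm$ by $*$. By (a), for each $\delta\in\Delta$ there is $\psi_\delta\in B[T]^h$ with
$$\psi_\delta(t)=\delta(\delta^{-1}*t)\qquad(t\in\gm),$$
and we take $\psi_1=T$. Among the elements $\delta*0$ choose one of maximal absolute value and call it $\ve$. Then $\ve\in\gp/\gq$, and we may assume that $\ve\neq0$.

If $g\notin I$ then $J_g\not\subseteq\gq$, and so $J_g\supseteq\gp$. Moreover, $\gp/\gq$ contains $\ve^{1/p^n}$ for every $n$. Hence for each $\delta\neq1$ and each $n$ there is $a_\delta\in B$ with $|a_\delta-\delta a_\delta|\ge|\ve|^{1/p^n}$. Taking $n$ large we achieve that
$$d=\prod_{\delta\ne1}(a_\delta-\delta a_\delta)\quad\text{satisfies}\quad|d|^2>|\ve|.$$
In $B\otimes_\bfZ B$ write $\prod_{\delta\ne1}(a_\delta\otimes1-1\otimes\delta a_\delta)=\sum_j\lambda_j\otimes\mu_j$. For $\gamma\in\Delta$, the sum $\sum_j\gamma(\lambda_j)\mu_j$ equals $d$ if $\gamma=1$ and vanishes otherwise. Therefore
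$$\sum_j\mu_j\sum_{\delta\in\Delta}\delta(\lambda_j)\psi_\delta'(0)=d.$$
So for some $\lambda=\lambda_j$ the Nash function $u=\sum_\delta\delta(\lambda)\psi_\delta$ satisfies $|u'(0)|\ge|d|$. Then $|u(0)|\le|\ve|<|u'(0)|^2$, and by Lemma \ref{newton} the function $u$ has exactly one zero in
$$D=\{t\in B:\ |t|<|u'(0)|\}.$$
The set $D$ is stable under $*$, because $|\delta*t|\le\max(|t|,|\ve|)$. The formula $u(t)=\sum_\delta\delta(\lambda\cdot(\delta^{-1}*t))$ shows that $u(\gamma*t)=\gamma(u(t))$ for all $\gamma\in\Delta$. Hence the zero of $u$ in $D$ is a fixed point.
\end{proof}

Condition (b) is automatic in height one, but it cannot be dropped in general.

\begin{exam}\label{badexam}
Let $K$ be the perfect hull of $\bfF_p((\pi))((s))$ with its valuation of height two. Let $L=K(\theta)$ with $\theta^p-\theta=s^{-1}$, let $g\theta=\theta+1$, and put $g*t=gt+\pi$. A fixed point has the form $\pi(a-\theta)$ with $a\in K$. But $a^p-a-s^{-1}$ has a pole in $s$ for every $a\in K$, so $|a-\theta|>|\pi|^{-1}$. Thus there is no fixed point in $L^\cc$.
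\end{exam}

\section{Perturbations of one-dimensional fields}\label{curvesec}
Throughout \S\ref{curvesec}, $C\subset E$ are $G$-stable subfields of $\Om$. We assume that $C$ is algebraically closed and that $E/C$ is finitely generated of transcendence degree one. We also fix a finite set $S\subset E^\times$.

\subsection{Uniformization}
The following is \cite[Theorem 2.1.8]{Tem1} for an algebraically closed ground field, in which case the smoothness hypothesis of that theorem is automatic. See also \cite{Kuh2} and \cite{Kuh4}.

\begin{theor}\label{unifth}
There is an element $z\in E$, transcendental over $C$, such that $E/C(z)$ is unramified. That is, $E^\circ$ is a localization of an \'etale $C(z)^\circ$-algebra.
\end{theor}

There are two cases.

(i) {\it $E/C$ is immediate.} Then $E$ and $C(z)$ have the same residue field, so $E^h=C(z)^h$.

(ii) {\it $E/C$ is not immediate.} Then $C(z)/C$ is not immediate either, because $\widetilde C$ is algebraically closed and $|C^\times|$ is divisible. Factoring rational functions, we find $c\in C$ such that $z-c$ is not $\sim$-equivalent to any element of $C$. After an affine change of $z$ over $C$, either $|z|\notin|C^\times|$, or $z$ is a unit whose residue is transcendental over $\widetilde C$. In both situations
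\begin{equation}\label{gauss}
\Big|\sum c_iz^i\Big|=\max_i|c_iz^i|\qquad(c_i\in C).
\end{equation}

\subsection{Invariant discs in the immediate case}
If $y\in E^\cc$ is transcendental over $C$, let $A_y\subset\Om^\circ$ be the image of $C^\circ[T]^h$ under $T\mapsto y$. This map is injective, since its source is a domain algebraic over $C^\circ[T]$. The ring $A_y$ is the ring of Nash functions on an open disc over $C$, and it is dominated by $\Om^\circ$.

\begin{prop}\label{invprop}
Assume that $E/C$ is immediate. Then $y$ can be chosen so that

(i) $S\subset C^\times A_y^\times$;

(ii) $A_y$ is $G$-stable;

(iii) $gy-y\in(\gp\cap C)A_y$ for every prime $\gp\subset\Om^\circ$ and every $g\in P_\gp$.
\end{prop}
\begin{proof}
Fix $z$ as in Theorem \ref{unifth}. The field $H=C(z)^h=E^h$ is $G$-stable. By a {\em coordinate} we mean an element $y=(z-c)/b$ with $c\in C$, $b\in C^\times$ and $|y|<1$. We say that $y$ is {\em finer} than $y_0=(z-c_0)/b_0$ if $|b|\le|b_0|$. In this case $y_0\in C^\cc+C^\circ y$, and so $A_{y_0}\subseteq A_y$.

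Step 1. {\it Each $f\in H^\times$ lies in $C^\times A_y^\times$ for all sufficiently fine coordinates $y$.} First let $f=z-a$ with $a\in C$. By immediacy there is $b\in C^\times$ with $z-a\sim b$. Then $y=(z-a-b)/b$ is a coordinate and $f=b(1+y)$. This proves the claim for all $f\in C(z)^\times$. Consequently, $\bigcup_yA_y$ is a henselian local ring that contains $C(z)^\circ$ and is dominated by $H^\circ$. So it equals $H^\circ$, and the claim follows because $|H^\times|=|C^\times|$. In particular, (i) holds for all sufficiently fine $y$.

Step 2. {\it Condition (ii) holds for all sufficiently fine $y$.} Fix $g\in G$. We claim that
\begin{equation}\label{linear}
gz\in C+C^\times yA_y^\times
\end{equation}
for all sufficiently fine $y$. Take any coordinate $y_0$. By Step 1 there is a coordinate $y_1$ with $g^{-1}y_0\in A_{y_1}$, so $y_0=\Psi(gy_1)$ for some $\Psi\in C^\circ[T]^h$. For all sufficiently fine $y$ we have $gy_1=\Theta(y)$ with $\Theta$ in the maximal ideal of $C^\circ[T]^h$, and $y_0=c+by$ with $c\in C^\cc$ and $0\ne b\in C^\circ$. Then $\Psi(\Theta(T))=c+bT$. Write $\Theta=\Theta(0)+T\Theta_1$. By (\ref{taylor}), $T\Theta_1$ divides $\Psi(\Theta)-\Psi(\Theta(0))=bT$. So $\Theta_1$ is a non-zero constant times a unit, by Lemma \ref{content}. Since $gz$ is an affine function of $gy_1$ over $C$, we obtain (\ref{linear}).

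The orbit of $z$ is finite, so any sufficiently fine $y$ satisfies (\ref{linear}) for all $g$ at once. For such $y$ and any $g$ we can write
$$gy=\alpha+\beta yu\qquad(\alpha\in C,\ \beta\in C^\times,\ u\in A_y^\times).$$
The group $G$ acts semilinearly on the space of differentials of $H/C$, which has basis $dy$. Hence $g\mapsto|d(gy)/dy|$ is a homomorphism from $G$ to the value group. It has finite image, so it is trivial. On the other hand, $d(gy)/dy=\beta(u+y\,du/dy)$ and $du/dy\in A_y$. Thus $|\beta|=1$, and $|gy|<1$ gives $|\alpha|<1$. So $gy$ lies in the maximal ideal of $A_y$, and therefore $gA_y\subseteq A_y$.

Step 3. {\it One more refinement gives (iii).} Choose a coordinate $y_1$ such that $y_1$ and all finer coordinates satisfy (i) and (ii). The set of elements $gy_1-y_1$ with $g\in G$ is finite. By Step 1 there is a finer coordinate $y$ such that all its non-zero members lie in $C^\times A_y^\times$. Write $y_1=c+by$.

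Let $g\in P_\gp$ and set $\ga=\gp\cap C$. Then $g$ acts trivially on $C^\circ/\ga$. Also $gy_1-y_1\in\gp$, and hence $gy_1-y_1\in\ga A_y$ by the choice of $y$. We compute in the domain $A_y/\ga A_y=(C^\circ/\ga)[T]^h$. If $b\notin\ga$, then $b\cdot gy\equiv gy_1-gc\equiv by$ gives $gy\equiv y$.

Suppose that $b\in\ga$. Since $A_{y_1}$ is $G$-stable, $gy_1=\Theta(y_1)$ for some $\Theta\in C^\circ[T]^h$. By (\ref{taylor}),
$$gb\cdot gy=\Theta(c+by)-gc\ \in\ \Theta(c)-gc+\Theta'(c)by+b^2A_y.$$
Dividing by $gb$ we find that $gy\equiv\alpha+ay$ modulo $\ga A_y$, with $\alpha,a\in C^\circ$. As $P_\gp$ is a pro-$p$-group, some power $g^{p^n}$ fixes $y$. So $a^{p^n}\equiv1$, and hence $a\equiv1$, modulo $\ga$. Finally $\alpha\equiv gy-y\equiv0$ modulo $\gp$, so $\alpha\in\ga$.
\end{proof}

\subsection{The disc of extensions}
Let $\sigma\colon C\to\Om$ be a perturbation.

\begin{prop}\label{discprop}
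There are a $G$-stable $C$-subalgebra $R\subset\Om$ containing $S$, an element $z\in R^\times$, and ring homomorphisms $\tau_t\colon R\to\Om$ extending $\sigma$, indexed by $t\in\Om^\cc$, with the following properties.

(i) $\tau_t(z)=z(1+t)$, and $\tau_t(s)\sim s$ for all $s\in S$.

(ii) The set of all $\tau_t$ is stable under $\tau\mapsto g\tau g^{-1}$ for each $g\in G$.

(iii) For each conjugate $w$ of $z$ there is $\Phi_w\in\Om^\circ[T]^h$ such that $\tau_t(w)=w(1+\Phi_w(t))$ for all $t$.

(iv) $\tau_t(gz/z)\in1+\gp$ for all $t$, all primes $\gp\subset\Om^\circ$ and all $g\in P_\gp$.
\end{prop}
\begin{proof}
Case 1. {\it $E/C$ is immediate.} Take $y$ as in Proposition \ref{invprop}, and set $z=1+y$ and $R=CA_y$. For $f\in C^\circ[T]^h$ define $\tau_t(f(y))=f^\sigma(y+zt)$, and extend $\tau_t$ to the localization $R$. The map $t\mapsto y+zt$ is a bijection of $\Om^\cc$. So the $\tau_t$ are exactly the extensions of $\sigma$ to $R$ that restrict to local homomorphisms $A_y\to\Om^\circ$. Since $\sigma$ commutes with $G$, this description gives (ii).

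Modulo $\Om^\cc$ we have $\tau_t(f(y))\equiv\sigma(f(0))\equiv f(0)\equiv f(y)$. Thus $\tau_t(s)\sim s$ for all $s\in C^\times A_y^\times$, which gives (i). A conjugate $w$ of $z$ is a unit $f(y)$ of $A_y$, and (iii) holds with $\Phi_w=w^{-1}f^\sigma(y+zT)-1$. For $g\in P_\gp$ we have $gz/z-1\in(\gp\cap C)A_y$. This implies (iv), because $\sigma$ preserves absolute values.

Case 2. {\it $E/C$ is not immediate.} Set $R=E$ and take $z$ as in Theorem \ref{unifth}, normalized so that (\ref{gauss}) holds. Let $N=\Om^\circ[T]^h$, with maximal ideal $\gn$, and let $N_\Om=\Om\otimes_{\Om^\circ}N$. Define
$$\theta\colon C[z]\to N_\Om,\qquad\sum c_iz^i\mapsto\sum\sigma(c_i)z^i(1+T)^i.$$
By (\ref{gauss}) and the relations $\sigma(c_i)\sim c_i$, we have
\begin{equation}\label{close}
\theta(f)\in f\cdot(1+\gn)
\end{equation}
for all $f\in C[z]$. So $\theta$ extends to $C(z)$, and (\ref{close}) continues to hold. In particular, $\theta$ restricts to a local homomorphism $C(z)^\circ\to N$ which induces on residue fields the inclusion into $\widetilde\Om=N/\gn$. Since $E/C(z)$ is unramified and $N$ is henselian, it extends to a local homomorphism $E^\circ\to N$ inducing the inclusion $\widetilde E\subset\widetilde\Om$. As $E^\times=C(z)^\times(E^\circ)^\times$, we obtain a homomorphism $\theta\colon E\to N_\Om$ that satisfies (\ref{close}) for all $f\in E$.

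Let $\tau_t$ be the composition of $\theta$ with evaluation at $t$. Then $\tau_t(f)\sim f$ for all $f\in E$. This gives (i), and taking $f=gz/z-1$ gives (iv). Property (iii) follows from (\ref{close}).

Conversely, let $\tau\colon E\to\Om$ be any extension of $\sigma$ with $\tau(f)\sim f$ for all $f$, and set $t=\tau(z)/z-1$. Then $\tau$ and $\tau_t$ agree on $C(z)$. Their restrictions to $E^\circ$ are local and induce the same map of residue fields, so $\tau=\tau_t$ because $E/C(z)$ is unramified. This describes the set of all $\tau_t$ in a $G$-invariant way and proves (ii).
\end{proof}

\begin{theor}\label{curveth}
There are a $G$-stable $C$-subalgebra $R\subset\Om$ containing $S$ and a $G$-equivariant homomorphism $\tau\colon R\to\Om$ which extends $\sigma$ and satisfies $\tau(s)\sim s$ for all $s\in S$.
\end{theor}
\begin{proof}
We use the notation of Proposition \ref{discprop}. The rule $g\tau_tg^{-1}=\tau_{g*t}$ defines an action of $G$ on $\Om^\cc$, and we need a fixed point. Evaluating both sides at $z$ we obtain
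\begin{equation}\label{action}
g*t=g(\Phi_w(t))=\Phi_w^g(gt),\qquad\text{where } w=g^{-1}z.
\end{equation}
Choose a finite Galois extension $L/K$ such that $z\in L$ and the finitely many functions $\Phi_w$ lie in $L^\circ[T]^h$. By (\ref{action}), the action preserves $L^\cc$. Since $\Phi_z(t)=t$, its restriction to $L^\cc$ factors through $\Gal(L/K)$. It satisfies condition (a) of Theorem \ref{fixth}.

Let us check condition (b). Any prime of $L^\circ$ lies under a prime $\gp\subset\Om^\circ$, and any element of its wild inertia group lifts to some $g\in P_\gp$. For $w=g^{-1}z$ we have
$$1+\Phi_w(t)=\frac{\tau_t(w)}{w}=(1+t)\,\frac{\tau_t(w/z)}{w/z}.$$
Here $w/z\in1+\gp$ by the definition of $P_\gp$, and $\tau_t(w/z)\in1+\gp$ by Proposition \ref{discprop}(iv). Hence $\Phi_w(t)\equiv t$ and $g*t\equiv gt\equiv t$ modulo $\gp$. Theorem \ref{fixth} now provides a fixed point $t$, and we take $\tau=\tau_t$.
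\end{proof}

\section{Definable sets}\label{defsec}
An elementary extension of our structure is again an RV-expansion of a perfect henselian field of characteristic $p$. So all previous results apply to it.

\subsection{Back and forth}

\begin{prop}\label{extprop}
Let $\sigma\colon C\to\Om$ be a perturbation, and assume that $K$ is $|C|^+$-saturated. Then for every $x\in K$, $\sigma$ extends to a perturbation of $C'=C(x)^a$.
\end{prop}
\begin{proof}
The field $C'$ is $G$-stable, and we may assume that $x\notin C$. For $a\in C'$ let $K_a$ be the Galois closure of $K(a)$ over $K$. We look for elements $\sigma'(a)\in K_a$ such that
\begin{gather*}
\sigma'(a+b)=\sigma'(a)+\sigma'(b),\qquad\sigma'(ab)=\sigma'(a)\sigma'(b),\qquad\sigma'(c)=\sigma(c),\\
\sigma'(a)\sim a,\qquad\sigma'(ga)=g\sigma'(a)
\end{gather*}
for all $a,b\in C'$, $c\in C$ and $g\in\Gal(K_a/K)$.

After a choice of basis, a finite Galois extension of $K$ is definable in $K$ with finitely many parameters, together with its automorphisms and its valuation ring. (The valuation ring is the preimage of $K^\circ$ under the norm.) So our requirements form a set of $|C|$ formulas, whose variables are the coordinates of the elements $\sigma'(a)$. By saturation it suffices to satisfy finitely many of them. These involve only elements of $S\cup\{0\}$ for some finite $G$-stable set $S\subset C'^\times$ containing $x$. Apply Theorem \ref{curveth} to $E=C(S)$. The resulting homomorphism $\tau$ is equivariant, so $\tau(a)\in K(a)$ for $a\in S$, and the elements $\tau(a)$ satisfy the given formulas.
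\end{proof}

\begin{proof}[Proof of Theorem \ref{elemth}]
If $K^*$ is an elementary extension of $K$, then its absolute Galois group acts on $\Om$ through $G$, so $\sigma$ remains a perturbation over $K^*$. We may therefore assume that $K$ is $|C|^+$-saturated.

Consider all perturbations $\sigma_1\colon C_1\to\Om$ with $|C_1|\le|C|$, and restrict each of them to $C_1\cap K$. These restrictions are isomorphisms between subfields of $K$. They preserve all relations of the RV-expansion, since $\sigma_1(a)\sim a$. The family is closed under inverses, and by Proposition \ref{extprop} each member extends to a member defined at any given $x\in K$. Thus it is a back-and-forth system, and all its members are elementary.
\end{proof}

\subsection{Proof of the main result}
Let $F\subseteq K$ be a subfield and let $a,a'\in K^n$. We call $a'$ an {\em $F$-neighbor} of $a$ if every polynomial over $F$ that vanishes at $a$ also vanishes at $a'$, and $|a_i'-a_i|<|f|$ for all $i$ and all $f\in F(a)^\times$.

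\begin{lem}\label{nearlem}
If $a'$ is an $F$-neighbor of $a$, then there is a perturbation of $C=F(a)^a$ that fixes $F$ pointwise and sends $a$ to $a'$. In particular, $a$ and $a'$ have the same type over $F$.
\end{lem}
\begin{proof}
Let $\gq$ be the set of $x\in\Om$ such that $|x|<|c|$ for all $c\in C^\times$. It is a prime ideal of $\Om^\circ$. It contains the elements $a_i'-a_i$, because $|C^\times|$ is the divisible hull of $|F(a)^\times|$. The ring $O=\Om^\circ_\gq$ is a perfect henselian valuation ring with maximal ideal $\gq$, and $C\subseteq O$.

The $F$-homomorphism $F[a]\to O$ sending $a$ to $a'$ is congruent to the inclusion modulo $\gq$. So it sends non-zero elements to units and extends to $F(a)$, with values in $K$. By Hensel's lemma and the uniqueness of $p$-th roots, it has exactly one extension $\sigma\colon C\to O$ that is congruent to the inclusion modulo $\gq$. This congruence implies that $\sigma(c)\sim c$. For $g\in G$ the map $g\sigma g^{-1}$ is another such extension, so it equals $\sigma$. The last assertion follows from Theorem \ref{elemth}.
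\end{proof}

\begin{proof}[Proof of Theorem \ref{mainth}]
For a given $U$, the first assertion is a first-order statement over $F$. So we may assume that $K$ is $(|F|+\aleph_0)^+$-saturated. Removing the intersections of distinct irreducible components, we may also assume that $V$ is irreducible.

Let $Y$ be the boundary of $X$ in $V(K)$. It is an $F$-definable set. Suppose that some $a\in Y$ lies over the generic point of $V$. Every neighborhood of $a$ in $V(K)$ meets both $X$ and its complement. By saturation there is $a'\in V(K)$ such that $|a_i'-a_i|<|f|$ for all $i$ and all $f\in F(a)^\times$, and exactly one of $a$ and $a'$ lies in $X$. Since $a$ is generic, $a'$ is an $F$-neighbor of $a$. This contradicts Lemma \ref{nearlem}.

Thus $Y$ is disjoint from the intersection of the sets $U(K)$, where $U$ runs through the non-empty open $F$-subvarieties of $V$. By saturation it is disjoint from one of them. This proves the first assertion, and the second follows by noetherian induction.
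\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Theorem \ref{mainth} with $V=\bfA^1_F$ shows that the boundary of an $F$-definable subset of $K$ is finite and consists of elements algebraic over $F$. A finite set is its own boundary, since the valuation is non-trivial. This gives (i) and the first part of (iii). A subfield with non-empty interior contains a ball around $0$, and hence equals $K$.

Let us prove (ii). If $c$ lies in the boundary of $\varphi(b,K)$, then there is $P\in\bfF_p[x,y]$ such that $P(b,c)=0$ and $P(b,y)\neq0$. For a fixed language, the RV-expansions of perfect henselian fields of characteristic $p$ form an elementary class. By compactness, finitely many polynomials $P$ suffice for all triples $(K,b,c)$. The products of all subsets of this finite set are as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{slimcor}]
Very slim fields and \'ez fields are algebraically bounded, and algebraically bounded fields are perfect, see \cite[\S2]{JY} and \cite[Theorem D]{WY}. Henselian fields of characteristic zero are very slim and \'ez by \cite[\S5]{JK} and \cite[Theorem C]{WY}. It remains to consider our field $K$.

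Every elementary extension of the ring $K$ embeds elementarily into the underlying ring of an elementary extension of the valued field $K$. So $K$ is very slim by Corollary \ref{maincor}(i). If $K$ is algebraically closed, it is \'ez by quantifier elimination. Otherwise $K$ is a large field whose \'etale open topology is the valuation topology \cite{JTWY}, and it is \'ez by Theorem \ref{mainth}.
\end{proof}

\subsection{Definable functions}

\begin{cor}\label{funcor}
Let $f\colon K^n\to K$ be definable over a subfield $F$. Then there are a dense open $U\subseteq\bfA^n_F$, a power $q$ of $p$ and a polynomial $P\in F[x,y]$ such that $f$ is continuous on $U(K)$ and $f(a)^q$ is a simple root of $P(a,y)$ for every $a\in U(K)$.
\end{cor}
\begin{proof}
The graph of $f$ has empty interior, so by Theorem \ref{mainth} it lies in the zero set of a non-zero $Q\in F[x,y]$. Choose $q$ so that the $q$-th powers of the roots of $Q\in F(x)[y]$ are separable over $F(x)$. Let $P\in F[x,y]$ be a polynomial, separable in $y$, that has these $q$-th powers as its roots. Then $f(a)^q$ is a simple root of $P(a,y)$ for all $a$ in $U(K)$, where $U$ is a suitable dense open subset. We may assume that the subvariety $V\subset U\times\bfA^1$ given by $P(x,y^q)=0$ is finite over $U$ and that all polynomials $P(a,y)$ with $a\in U(K)$ are separable.

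By Theorem \ref{mainth}, after shrinking $U$ the graph of $f|_{U(K)}$ is open in $V(K)$. The projection $V(K)\to U(K)$ is open, by the implicit function theorem for henselian fields and because $y\mapsto y^q$ is a homeomorphism of $K$. So its restriction to the graph is an open bijection, and $f$ is continuous on $U(K)$.
\end{proof}

\subsection{A uniform Krasner lemma}
Let $X\to Z$ be a morphism of affine $K$-varieties and let $Y\to X$ be finite \'etale. For $s\in Z(K)$ let $\calE(s)$ be the set of isomorphism classes of the finite \'etale $K$-schemes $Y_x$, where $x$ runs through $X_s(K)$. This set is usually infinite, whereas Krasner's lemma controls only one class at a time.

\begin{theor}\label{krasth}
There is a dense open $U\subseteq Z$ such that $s\mapsto\calE(s)$ is locally constant on $U(K)$.
\end{theor}
\begin{proof}
All data are defined over a finitely generated subfield $F$, and the relation $\calE(s)=\calE(s')$ is $F$-definable. As in the proof of Theorem \ref{mainth}, we may assume that $K$ is $\aleph_1$-saturated, and it suffices to show that $\calE(s)=\calE(s')$ whenever $s'$ is an $F$-neighbor of $s$.

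By Lemma \ref{nearlem} there is a perturbation $\sigma$ that fixes $F$ and sends $s$ to $s'$. Given $x\in X_s(K)$, use Proposition \ref{extprop} to extend $\sigma$ to $F(x)^a$. Then $\sigma(x)\in X_{s'}(K)$, and $\sigma$ induces a $G$-equivariant bijection $Y_x(\Om)\to Y_{\sigma(x)}(\Om)$. Hence $Y_x\cong Y_{\sigma(x)}$, and so $\calE(s)\subseteq\calE(s')$. The same argument with $\sigma^{-1}$ gives the opposite inclusion.
\end{proof}

\begin{exam}
Perfectness is needed here as well. Consider the covers $y^p-y=sx^p$ of the $x$-line over $k=\bfF_p((t))$, with $p>2$, and let a dot denote $d/dt$. Suppose that $s,s'\notin k^p$ and $\calE(s)=\calE(s')$. Then for each $x\in k$ there are $x',y\in k$ with $sx^p-s'x'^p=y^p-y$. Differentiating gives $\dot sx^p-\dot s'x'^p=-\dot y$, and $|\dot y|$ is at most a constant times $\max(1,|x|,|x'|)$. Letting $x\to\infty$ we find that $\dot s'/\dot s\in k^p$. If this held for both $s'=s+t^{pn+1}$ and $s'=s+t^{pn+2}$, we would get $t\in k^p$. So $\calE$ is not locally constant at any point of $k\setminus k^p$.
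\end{exam}

\end{document}
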